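# An entanglement area law for gapless anharmonic crystals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the ground state of a quantum crystal with convex, elliptic, finite-range interactions obeys an entanglement area law in every dimension $d\ge2$, for regions of every shape. No spectral gap, weak coupling or translation invariance is assumed. This proves, for convex potentials, a 2007 conjecture of Cramer, Eisert and Plenio on interacting critical bosons. It covers the quantum Fermi–Pasta–Ulam $\beta$-lattice and the massless lattice scalar field. The main tool is a nonlinear version of the Laplace–Stieltjes method of Benzi and Simoncini for the decay of functions of banded matrices.

## 1. Introduction

### Previous results

Bombelli, Koul, Lee and Sorkin [1] and Srednicki [2] predicted that the vacuum entanglement entropy of a region is proportional to its boundary area. The main rigorous results are as follows.

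- **Gapped harmonic lattices.** The area law holds for all regions [3, 4], with constants that diverge as the gap closes. The proof in [4] uses decay bounds for functions of banded matrices. In disordered harmonic systems, localization can replace the gap [5].
- **The massless harmonic lattice.** Cramer, Eisert and Plenio [6] proved the area law for half of a torus, by decoupling the system into chains. For squares there is numerical evidence [7].
- **Interacting bosons.** Area laws are known for gapped chains [8]. In any dimension, Brandão and Cramer [9] bound the entropy of a cube of side $\ell$ by $O(\ell^{d-1}\log\ell)$, assuming an exponentially small specific heat. If the specific heat is $O(T^\gamma)$, as expected for phonons, their bound is $O(\ell^{d-1+1/(\gamma+1)})$.
- **Spin systems.** A recent preprint [10] proves the two-dimensional area law assuming a gap and finite local dimension. Certain gapless frustration-free models obey an area law by construction [11].

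The paper [6] closes with the conjecture that critical bosons obey an area law in dimensions above one "even for models that go beyond quadratic Hamiltonians considered here and are thus truly interacting."

### New results

Let $d\ge2$ and $q\ge1$, and let $\Lambda\subset\mathbb Z^d$ be finite. Lattice distances are taken in the sup norm. Configurations $\phi\in(\mathbb R^q)^\Lambda$ are extended by zero outside $\Lambda$. Let $h\ge0$ be the graph Laplacian of $\mathbb Z^d$, acting componentwise. For a matrix $M$ we write $M_{XY}$ for a block, and $M_X=M_{XX}$.

Consider
$$H=-\tfrac12\Delta_\phi+W(\phi),\qquad W=W_0+\sum_{z\in\Lambda}\Phi_z .$$
Our potentials are strongly convex, so $H$ has a unique normalized ground state $\psi>0$. Let $\mu=\psi^2\,d\phi$, with expectation $\mathbb E$. For constants $a,b>0$ and $r\ge1$ we assume:

**(H1)** $W_0$ is smooth, its Hessian satisfies $(W_0'')_{xy}=0$ for $|x-y|>r$, and $a\,h_\Lambda\le W_0''(\phi)\le bI$ for all $\phi$.

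**(H2)** Each $\Phi_z$ is a smooth convex function of the $\phi_x$ with $|x-z|\le r$. Its Hessian grows at most polynomially, and $\mathbb E\|\Phi_z''\|^p\le b^p$ for $p=200d^2$.

For $A\subset\Lambda$ let $B=\Lambda\setminus A$. Let $\rho_A$ be the reduced density matrix of $\psi$, and $S(A)=-\operatorname{Tr}\rho_A\log\rho_A$. Let $\partial A$ be the set of edges of $\mathbb Z^d$ with exactly one end in $A$.

**Theorem 1.** *Under (H1) and (H2), every $A\subset\Lambda$ satisfies*
$$S(A)\le C\,|\partial A|,$$
*where $C$ depends only on $d,q,r$ and $b/a$.*

The moment condition is void when the $\Phi_z$ vanish, and it holds automatically in the standard quartic models.

**Corollary 2.** *Let $0\le m,g_1,g_2\le K$ and*
$$W=\sum_{\text{edges }xy}\Big(\tfrac12|\phi_x-\phi_y|^2+g_1|\phi_x-\phi_y|^4\Big)+\sum_x\Big(\tfrac12m^2|\phi_x|^2+g_2|\phi_x|^4\Big).$$
*Then $S(A)\le C(d,q,K)|\partial A|$ for all $A\subset\Lambda$. If $m=g_2=0$ and $\Lambda$ is a cube of side $\ell$, the spectral gap of $H$ is at most $C/\ell$.*

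The order of the bound is optimal.

**Theorem 3.** *Let $q=1$ and let $W=W_0$ satisfy (H1). Suppose $W''_{xy}\le0$ for $x\ne y$, and $W''_{xy}\le-a$ when $xy$ is an edge. Then $S(A)$ is at least $c(d,b/a)>0$ times the number of edges joining $A$ to $B$.*

To my knowledge, Theorem 1 is the first area law for interacting acoustic phonons, and for general regions it is new even for the massless harmonic lattice. By lower semicontinuity of entropy, the bound passes to any trace-norm limit of $\rho_A$ as $\Lambda\uparrow\mathbb Z^d$.

**Scope.** The conjecture in [6] does not specify a precise class of Hamiltonians. Some ellipticity is needed, since an array of uncoupled massless chains violates the area law by a logarithm [12]. Convexity is a restriction of our method: we do not treat, for example, the critical point of a double-well potential.

### Method

Benzi and Simoncini [13] bound the entries of $f(M)$, for banded $M$, by writing $f(M)$ as a mixture of exponentials $e^{-\tau M}$ and integrating their Gaussian-type decay. For a harmonic crystal, $Q=-(\log\psi)''$ equals $(W'')^{1/2}$, so this method applies directly.

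For an anharmonic crystal, $Q$ depends on $\phi$ and is not a matrix function of $W''$. We show that the mixture formula survives, with the same weights, if powers are replaced by ordered products over the leaves of a branching diffusion (§3). This gives decay of $Q$ (§4). A transport argument bounds the entropy in terms of $Q_{AB}$ (§5), and a multiscale count finishes the proof (§6).

## 2. Preliminaries

Rescaling $\phi$ by $a^{1/4}$ reduces everything to the case $a=1$, which we assume from now on. Constants $C,c$ depend only on $d,q,r,b$. We may assume that $A$ and $B$ are nonempty.

We use the following known results.

- **Prékopa** (see [14]). Marginals of log-concave functions are log-concave.
- **Brascamp–Lieb** [14]. If a probability density $e^{-U}$ satisfies $U''\ge M$ for a constant matrix $M>0$, then $\operatorname{Var}f\le\mathbb E\langle\nabla f,M^{-1}\nabla f\rangle$.
- **Caffarelli** [15] (see also [16]). Let $\gamma$ be a nondegenerate Gaussian measure on a Euclidean space, with any covariance. Every probability measure $e^{-V}\gamma$ with $V$ convex is the image of $\gamma$ under a 1-Lipschitz map.
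- **Gibbs' principle.** The entropy of a density matrix $\rho$ is at most $\operatorname{Tr}(\rho\mathcal K)+\log\operatorname{Tr}e^{-\mathcal K}$, for any $\mathcal K\ge0$ with $e^{-\mathcal K}$ of trace class.

Let $\Omega=h^{1/2}$ on $\mathbb Z^d$. For finite $X\subset\mathbb Z^d$ put $G^X=(\Omega_X)^{-1}$.

**Lemma 4.** *For $x,y\in X$ and $\ell\ge1$,*
$$0\le G^X_{xy}\le C(1+|x-y|)^{1-d},\tag{1}$$
$$\sum_{y'\in X:\ \operatorname{dist}(y',X^c)\le\ell}G^X_{xy'}\le C\ell^{d+1}.\tag{2}$$

*Proof.* The convolution kernels of $G=h^{-1/2}$ and of $\Omega$ are given by
$$G=\frac1{\sqrt\pi}\int_0^\infty e^{-\tau h}\frac{d\tau}{\tau^{1/2}},\qquad \Omega=\frac1{2\sqrt\pi}\int_0^\infty (I-e^{-\tau h})\frac{d\tau}{\tau^{3/2}}.$$
Since $h$ is a Kronecker sum, the kernel of $e^{-\tau h}$ is $\prod_jk_\tau(x_j)$, where $k_\tau$ is the heat kernel of $\mathbb Z$. It satisfies the standard bounds $k_\tau(n)\le C(1+\tau)^{-1/2}e^{-|n|/\sqrt{1+\tau}}$, and $k_\tau(n)\ge c\tau^{-1/2}$ for $\tau\ge\max(1,n^2)$. Integration gives
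$$0\le G(x)\le C(1+|x|)^{1-d},\qquad \Omega(x)\le-c|x|^{-d-1}\ \ (x\ne0),\qquad\sum_x\Omega(x)=0 .$$

The matrix $\Omega_X$ is positive definite with nonpositive off-diagonal entries, so $G^X$ has nonnegative entries. Entrywise, $\Omega_XG_X=I-\Omega_{XX^c}G_{X^cX}\ge I$. Multiplying by $G^X$ gives (1).

Finally, $(\Omega_X\mathbf 1)_y=\sum_{x\notin X}|\Omega(x-y)|\ge c\operatorname{dist}(y,X^c)^{-d-1}$. Now (2) follows from $G^X\Omega_X\mathbf 1=\mathbf 1$. ∎

Write $\psi=e^{-u}$ and $Q=u''$. The function $u$ is smooth.

**Lemma 5.** *We have $Q\ge(h_\Lambda)^{1/2}\ge\Omega_\Lambda$. If $W''\le LI$ everywhere, then $Q\le2\sqrt L\,I$. The moment condition is not needed here.*

*Proof.* The lower bound follows the argument of [14, §6]. Translate $\phi$ so that $W$ is minimal at $0$. Then $V=W-\frac12\langle\phi,h_\Lambda\phi\rangle$ is convex and bounded below. The ground state of $H_0=H-V$ is proportional to $\psi_0=\exp(-\frac12\langle\phi,(h_\Lambda)^{1/2}\phi\rangle)$.

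Consider the functions $\psi_0f$ with $f$ log-concave. Multiplication by $e^{-tV}$ preserves this class. By Mehler's formula, $e^{-tH_0}$ acts on $f$ by a Gaussian convolution and a linear change of variable, up to a constant. So it also preserves the class, by Prékopa's theorem. Trotter's formula, followed by $t\to\infty$, shows that $\psi/\psi_0$ is log-concave. This is the first inequality. The second follows from $(\Omega_\Lambda)^2\le(\Omega^2)_\Lambda=h_\Lambda$.

For the upper bound, let $E_0$ be the ground energy and $(\omega_s)$ a Brownian bridge from $0$ to $0$ on $[0,t]$. The Feynman–Kac formula for $\psi=e^{-t(H-E_0)}\psi$ writes $\psi(\phi)$ as a positive mixture, over $y$ and $\omega$, of the functions
$$\exp\Big(-\frac{|\phi-y|^2}{2t}-\int_0^tW\big((1-\tfrac st)\phi+\tfrac sty+\omega_s\big)\,ds\Big).$$
Each becomes log-convex in $\phi$ after multiplication by $\exp(\frac12(\frac1t+\frac{tL}3)|\phi|^2)$. Mixtures of log-convex functions are log-convex, so $Q\le\frac1t+\frac{tL}3$. Take $t=L^{-1/2}$. ∎

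**In §§3–6 we assume that $W''\le LI$ for some finite $L$.** No constant will depend on $L$, and the assumption is removed in §7.

## 3. A nonlinear subordination formula

Define $c_n$ by $1-\sqrt{1-z}=\sum_{n\ge1}c_nz^n$. Then
$$c_1=\tfrac12,\qquad c_n=\tfrac12\sum_{i=1}^{n-1}c_ic_{n-i}\ \ (n\ge2),\qquad 0<c_n\le Cn^{-3/2}.$$

**Proposition 6.** *Let $0<\varepsilon\le1/(4L)$ and $\Pi=I-\varepsilon W''$. For each $n$ there is a probability kernel from $\phi$ to lists $(\phi^1,\dots,\phi^n)$ of configurations such that*
$$Q(\phi)=\varepsilon^{-1/2}\Big(I-\sum_{n\ge1}c_n\,\mathbb E_\phi\big[\Pi(\phi^n)\cdots\Pi(\phi^1)\big]\Big).\tag{3}$$
*If $\phi$ has law $\mu$, then each $\phi^i$ has law $\mu$.*

For constant $W''$, (3) is the discrete Laplace–Stieltjes formula for $(W'')^{1/2}$. Solving a quadratic equation by branching is an idea of McKean [17].

*Proof.* The eigenvalue equation reads $\frac12\Delta u-\frac12|\nabla u|^2+W=E_0$. Differentiating twice gives
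$$\mathcal LQ=Q^2-W'',\qquad\mathcal L=\tfrac12\Delta-\nabla u\cdot\nabla ,$$
where $\mathcal L$ acts entrywise. Put $\lambda=\varepsilon^{-1/2}$ and $X=I-Q/\lambda$. Then
$$(2\lambda-\mathcal L)X=\lambda(X^2+\Pi).$$
Since $h_\Lambda>0$, we have $\sup_\phi\|\Pi\|<1$, and Lemma 5 gives $\sup_\phi\|X\|<1$.

The diffusion generated by $\mathcal L$ has Lipschitz drift and invariant measure $\mu$. Let $\mathcal R$ be the Markov kernel that runs it for an independent exponential time of rate $2\lambda$. Both $X$ and $\mathcal LX$ are bounded, so Itô's formula gives
$$X=\tfrac12\mathcal R(X^2+\Pi).\tag{4}$$

Define the lists recursively. From $\phi$, take one $\mathcal R$-step to $\phi'$. If $n=1$, output $\phi'$. Otherwise choose $i\in\{1,\dots,n-1\}$ with probability $c_ic_{n-i}/(2c_n)$, generate independent lists of lengths $i$ and $n-i$ from $\phi'$, and concatenate them. Since $\mathcal R$ preserves $\mu$, the claim about marginals follows by induction.

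Let $X_n$ be the $n$-th term of the series in (3). By construction,
$$X_1=\tfrac12\mathcal R\Pi,\qquad X_n=\tfrac12\mathcal R\sum_{i=1}^{n-1}X_{n-i}X_i .$$
Thus $\tilde X=\sum X_n$ solves (4). Also $\sup\|\tilde X\|\le\sum c_n(\sup\|\Pi\|)^n<1$. Subtracting the two equations gives
$$\sup\|X-\tilde X\|\le\tfrac12\big(\sup\|X\|+\sup\|\tilde X\|\big)\sup\|X-\tilde X\| .$$
Hence $X=\tilde X$. ∎

## 4. Decay of $Q$

We write $\|\cdot\|_{\rm HS}$ for the Hilbert–Schmidt norm. Matrices indexed by $\Lambda$ are extended by zero.

**Proposition 7.** *Let $Z$ be a cube of $R^d$ sites, and $O=\{x:\operatorname{dist}(x,Z)\ge R\}$. Then*
$$\mathbb E\|Q_{OZ}\|_{\rm HS}^2\le CR^{-7/4}.$$

*Proof.* Set
$$\eta=\frac1{14d},\qquad\theta=R^{\eta-1},\qquad s=R^{2-3\eta}.$$
Apply Proposition 6 with $\varepsilon=s/n_0$, where the integer $n_0$ is so large that $\varepsilon\le\min(1,1/(4L))$ and $n_0\varepsilon^2L^2\le1$. Fix $n$ and let $\phi$ have law $\mu$. Write $\Pi_i=\Pi(\phi^i)$ and $P_j=\Pi_j\cdots\Pi_1$. All these matrices are contractions.

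**Step 1: localization.** We use exponential weights, as in the Davies–Gaffney method. Let
$$\zeta(\phi)=\max\{\|W''_{xy}(\phi)\|:\operatorname{dist}(x,Z)\le R+2r\}.$$
The matrix $W''$ has range at most $2r$, so (H1) and (H2) give $\|\zeta\|_{L^p(\mu)}\le CR^{d/p}$. Put $k=\min(n,n_0)$ and $J=\varepsilon\sum_{i\le k}\zeta(\phi^i)$. Since each $\phi^i$ has law $\mu$,
$$\|J\|_{L^p}\le Ck\varepsilon R^{d/p}.\tag{5}$$

Let $w_x=\theta\min(\operatorname{dist}(x,Z),R)$. The matrix $e^wW''e^{-w}$ has norm at most $CL$. Its symmetric part has blocks $W''_{xy}\cosh(w_x-w_y)$, so it differs from $W''\ge0$ by a matrix of norm at most $C\theta^2\zeta$. Therefore
$$\|e^w\Pi_ie^{-w}\|^2\le1+C\varepsilon\theta^2\zeta(\phi^i)+C\varepsilon^2L^2 .$$

Let $Z^+$ be the $2r$-neighbourhood of $Z$. We have $w\le2r$ on $Z^+$ and $w=R^\eta$ on $O$. So for $0\le i\le j\le k$,
$$\|1_O\Pi_j\cdots\Pi_{i+1}1_{Z^+}\|\le\xi:=\min\big(1,\;Ce^{C\theta^2J-R^\eta}\big).\tag{6}$$
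Since $\theta^2s=R^{-\eta}$, Markov's inequality and (5) give $\mathbb P(\theta^2J>1)\le CR^{d-\eta p}\le CR^{-13d}$. Hence
$$\|\xi\|_{L^4}\le CR^{-3d}.\tag{7}$$

**Step 2: short products.** Let $n\le n_0$. Telescoping $P_n-I$ gives
$$1_OP_n1_Z=-\varepsilon\sum_{i=1}^n1_O\Pi_n\cdots\Pi_{i+1}1_{Z^+}W''(\phi^i)1_Z .$$
By (6), its Hilbert–Schmidt norm is at most $CR^{d/2}J\xi$. By (5), (7) and Hölder's inequality,
$$\big(\mathbb E\|1_OP_n1_Z\|_{\rm HS}^2\big)^{1/2}\le Cn\varepsilon R^{-3}.\tag{8}$$

**Step 3: long products.** Let $n>n_0$. We use a Nash-type frequency splitting. Put $Y_j=P_j1_Z$ and $y_j=\|Y_j\|_{\rm HS}^2$. Since $\Pi^2\le\Pi\le I-\varepsilon h_\Lambda$,
$$y_{j+1}\le y_j-\varepsilon\operatorname{Tr}(Y_j^{\mathsf T}hY_j).$$

Let $F$ be the spectral projection of $h$ on $[0,\nu]$, where $\nu=R^{4\eta-2}$. Then $h\ge\nu(I-F)$, and by the Fourier transform the diagonal entries of $F$ are at most $C\nu^{d/2}$. The complement of $O$ has at most $(3R)^d$ sites. So for $j\le n_0$,
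$$\|FY_j\|_{\rm HS}\le\|F1_{O^c}\|_{\rm HS}+\|1_OY_j\|_{\rm HS}\le CR^{d\eta}+CR^{d/2}\xi .$$
It follows that
$$y_{j+1}\le(1-\varepsilon\nu)y_j+C\varepsilon\nu\,(R^{2d\eta}+R^d\xi^2).$$
Now $y_0\le qR^d$ and $n_0\varepsilon\nu=R^\eta$. Hence
$$y_n\le y_{n_0}\le qR^de^{-R^\eta}+C(R^{2d\eta}+R^d\xi^2).$$
By (7),
$$\big(\mathbb E\|1_OP_n1_Z\|_{\rm HS}^2\big)^{1/2}\le CR^{d\eta}.\tag{9}$$

**Step 4: summation.** Insert (8) and (9) in (3), using the inequalities of Jensen and Minkowski:
$$\big(\mathbb E\|Q_{OZ}\|_{\rm HS}^2\big)^{1/2}\le Cs^{1/2}R^{-3}+Cs^{-1/2}R^{d\eta}\le CR^{-1+(d+3/2)\eta}.$$
Finally, $(d+\frac32)\eta\le\frac18$ for $d\ge2$. ∎

## 5. An entropy bound for log-concave wave functions

Define
$$\Gamma=(G^\Lambda)_A,\qquad T(\phi)=\Gamma^{1/2}\,Q_{AB}(\phi)\,(G^B)^{1/2}.$$
Let $t_1\ge t_2\ge\dots$ be the eigenvalues of $\mathbb E[TT^{\mathsf T}]$, with orthonormal eigenvectors $e_j$.

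**Proposition 8.** *For any positive numbers $\kappa_j$,*
$$S(A)\le\sum_j\Big(\tfrac14\kappa_jt_j-\log(1-e^{-\kappa_j})\Big).$$

The proof borrows E. Milman's idea of comparing spectra through a contraction [18].

*Proof.* Write $\phi=(\alpha,\beta)$ for the restrictions to $A$ and $B$. Let $\mu_A,\mu_B$ be the marginal densities, and put
$$f_\beta(\alpha)=\frac{\psi(\alpha,\beta)}{\sqrt{\mu_A(\alpha)\mu_B(\beta)}}.$$
Each $f_\beta$ is a smooth unit vector of $L^2(\mu_A)$. Division by $\sqrt{\mu_A}$ is a unitary map that carries $\rho_A$ to $\int|f_\beta\rangle\langle f_\beta|\,d\mu_B$.

For a direction $v$ in the $\alpha$ variables, $\partial_v\log f_\beta=-\partial_vu+\mathbb E[\partial_vu\mid\alpha]$. Given $\alpha$, the law of $\beta$ has a potential with Hessian $2Q_B\ge2\Omega_B$. The Brascamp–Lieb inequality therefore gives
$$\iint|\partial_vf_\beta|^2\,d\mu_A\,d\mu_B=\mathbb E\operatorname{Var}(\partial_vu\mid\alpha)\le\tfrac12\mathbb E\langle v,Q_{AB}G^BQ_{BA}v\rangle .\tag{10}$$

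Introduce coordinates $z_j$ by $\alpha=\sum_jz_j(\kappa_j/2)^{1/2}\Gamma^{1/2}e_j$. Then (10) yields
$$\iint|\nabla_zf_\beta|^2\,d\mu_A\,d\mu_B\le\tfrac14\sum_j\kappa_jt_j .\tag{11}$$

By Lemma 5, $\mu$ has a log-concave density with respect to the centered Gaussian of covariance $\frac12G^\Lambda$. Under that Gaussian, $\beta$ is a linear function of $\alpha$ plus independent Gaussian noise. By Prékopa's theorem, $\mu_A$ has a log-concave density with respect to the centered Gaussian $\gamma$ of covariance $\frac12\Gamma$. Under $\gamma$, the $z_j$ are independent with variances $1/\kappa_j$.

Caffarelli's theorem gives a map $\Theta$, 1-Lipschitz in the $z$ coordinates, that pushes $\gamma$ to $\mu_A$. Composition with $\Theta$ is an isometry $L^2(\mu_A)\to L^2(\gamma)$. Hence
$$\rho'=\int|f_\beta\circ\Theta\rangle\langle f_\beta\circ\Theta|\,d\mu_B$$
has entropy $S(A)$.

The Ornstein–Uhlenbeck operator $\mathcal K=\sum_j(-\partial_{z_j}^2+\kappa_jz_j\partial_{z_j})$ has quadratic form $\int|\nabla_zf|^2d\gamma$, and $\operatorname{Tr}e^{-\mathcal K}=\prod_j(1-e^{-\kappa_j})^{-1}$. Since $|\nabla(f\circ\Theta)|\le|\nabla f|\circ\Theta$ almost everywhere, (11) gives $\operatorname{Tr}(\rho'\mathcal K)\le\frac14\sum\kappa_jt_j$. Apply Gibbs' principle. ∎

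## 6. The area law for bounded Hessians

### Decomposition into scales

For $R=1,2,4,\dots$, tile $\mathbb Z^d$ by dyadic cubes of $R^d$ sites. Call an ordered pair $(Z,Z')$ of such cubes *admissible* if $\operatorname{dist}(Z,Z')\ge R$ while their parent cubes are at distance less than $2R$.

Every pair of distinct sites lies in $Z\times Z'$ for exactly one admissible pair. The set $Z\cup Z'$ has diameter at most $6R$, and each cube belongs to at most $C$ admissible pairs.

Fix $R$. Let $i$ index the admissible pairs at this scale for which $A_i=A\cap Z_i$ and $B_i=B\cap Z_i'$ are both nonempty. Put
$$T_R=\sum_i\Gamma^{1/2}\,1_{A_i}Q1_{B_i}\,(G^B)^{1/2}.$$
Then $T=\sum_RT_R$.

**Lemma 9.** $\ \mathbb E\|T_R\|_{\rm HS}^2\le CR^{-1/5}|\partial A|$.

*Proof.* Let $m_i$ be the number of edges of $\partial A$ inside the $6R$-neighbourhood of $Z_i$. Then $\sum_im_i\le C|\partial A|$.

Join each $x\in A_i$ to each $y\in B_i$ by the path that changes the coordinates in order. This path crosses one of those $m_i$ edges. A given edge lies on at most $CR^{d+1}$ such paths, since it determines $d-1$ of the $2d$ coordinates of $(x,y)$. Thus
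$$m_i\ge1,\qquad(|A_i||B_i|)^{1/d}\le(CR^{d+1}m_i)^{1/d}\le CR^{3/2}m_i .\tag{12}$$

Expanding the square and using Proposition 7 gives
$$\mathbb E\|T_R\|_{\rm HS}^2\le CR^{-7/4}\sum_{i,j}\|\Gamma_{A_iA_j}\|\,\|G^B_{B_iB_j}\| .\tag{13}$$

Let $\delta_{ij}=1+\operatorname{dist}(Z_i,Z_j)/R$. For $x\in A_i$, (1) gives
$$\sum_{x'\in A_j}\Gamma_{xx'}\le C|A_j|^{1/d}\delta_{ij}^{1-d}.$$
For bounded $\delta_{ij}$, this follows by comparing $A_j$ with a ball of the same size around $x$. For large $\delta_{ij}$, it follows from $|A_j|\le|A_j|^{1/d}R^{d-1}$. The same reasoning applies to $G^B$. By Schur's test,
$$\|\Gamma_{A_iA_j}\|\le C\frac{(|A_i||A_j|)^{1/(2d)}}{\delta_{ij}^{d-1}},\qquad\|G^B_{B_iB_j}\|\le C\frac{(|B_i||B_j|)^{1/(2d)}}{\delta_{ij}^{d-1}}.\tag{14}$$

*Terms with $\delta_{ij}\le R^{2d+2}$.* For each $i$, at most $C\ell^d$ indices $j$ have $\delta_{ij}\le\ell$. Since $2(d-1)\ge d$, the sum of $\delta_{ij}^{-2(d-1)}$ over the present range of $j$ is at most $C\log(2R)$. By (14), the inequality $2st\le s^2+t^2$, and (12), these terms contribute to the sum in (13) at most
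$$C\log(2R)\sum_i(|A_i||B_i|)^{1/d}\le CR^{3/2}\log(2R)\,|\partial A| .$$

*Terms with $\delta_{ij}>R^{2d+2}$.* Here (14) gives $\|\Gamma_{A_iA_j}\|\le CR^{-2d-1}$. Every site of $B_j$ is within $6R$ of $A$, and each site lies in at most $C$ of the sets $B_j$. So (2) gives
$$\sum_j\|G^B_{B_iB_j}\|\le\sum_{y\in B_i}\sum_j\sum_{y'\in B_j}G^B_{yy'}\le CR^{2d+1}.$$
There are at most $\sum m_i\le C|\partial A|$ indices $i$, so these terms contribute at most $C|\partial A|$.

Thus (13) is at most $CR^{-1/4}\log(2R)|\partial A|$. ∎

### Summing the entropy

Lemma 9 and Minkowski's inequality give $\sum_jt_j=\mathbb E\|T\|_{\rm HS}^2\le C|\partial A|$.

Let $\mathcal V_R$ be the image under $\Gamma^{1/2}$ of the vectors supported on $\{x\in A:\operatorname{dist}(x,B)\le6R\}$. This space does not depend on $\phi$. Its dimension is at most $j_R=C_1R^d|\partial A|$, for a suitable integer constant $C_1$. It contains the range of $T_{R'}$ for every $R'\le R$.

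By Ky Fan's principle, $\sum_{j>j_R}t_j$ is at most the trace of $\mathbb E[TT^{\mathsf T}]$ compressed to $\mathcal V_R^\perp$. Hence
$$\sum_{j>j_R}t_j\le\mathbb E\Big\|\sum_{R'>R}T_{R'}\Big\|_{\rm HS}^2\le CR^{-1/5}|\partial A| .$$

Take $\kappa_j=2\log(2+j/|\partial A|)$ in Proposition 8. Splitting into the ranges $j\le j_1$ and $j_R<j\le j_{2R}$ gives
$$\sum_j\kappa_jt_j\le C|\partial A|\sum_{R=1,2,4,\dots}R^{-1/5}\log(2R)\le C|\partial A| .$$
Also
$$-\sum_j\log(1-e^{-\kappa_j})\le2\sum_{j\ge1}(2+j/|\partial A|)^{-2}\le|\partial A| .$$
This proves $S(A)\le C|\partial A|$ whenever $W''$ is bounded, with $C$ independent of $L$.

## 7. Proofs of Theorem 1 and Corollary 2

*Proof of Theorem 1.* Fix $\Lambda$. Replace each $\Phi=\Phi_z$ by its Moreau envelope
$$\Phi^{(k)}(\phi)=\min_y\big(\Phi(y)+\tfrac k2|\phi-y|^2\big).$$
It is smooth and convex, depends on the same variables, and increases to $\Phi$ as $k\to\infty$. The minimizer $y_k(\phi)$ is 1-Lipschitz in $\phi$ and tends to $\phi$. Moreover
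$$(\Phi^{(k)})''(\phi)=\Phi''(y_k)\big(I+\Phi''(y_k)/k\big)^{-1}.$$
These Hessians are bounded by $k$, converge pointwise to $\Phi''$, and obey a polynomial bound uniform in $k$.

Let $H_k$ and $\psi_k$ be the corresponding Hamiltonians and ground states. For $j\le k$,
$$\langle\psi_k,H_j\psi_k\rangle\le\langle\psi_k,H_k\psi_k\rangle\le E_0 .$$
Since $H_1$ has compact resolvent, $(\psi_k)$ is precompact in $L^2$. By lower semicontinuity and monotone convergence, every limit point has $H$-energy at most $E_0$. Hence $\psi_k\to\psi$.

The measures $\psi_k^2\,d\phi$ have bounded second moments, and they are uniformly strongly log-concave by Lemma 5. So each of their moments is bounded uniformly in $k$. By uniform integrability,
$$\int\|(\Phi_z^{(k)})''\|^p\,\psi_k^2\,d\phi\to\mathbb E\|\Phi_z''\|^p .$$
Thus $H_k$ satisfies (H1) and (H2) with $2b$ in place of $b$ for large $k$, and §6 applies to $\psi_k$. The reduced states converge in trace norm, and entropy is lower semicontinuous. ∎

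*Proof of Corollary 2.* Let $W_0$ be the quadratic part, and assign each quartic term to one of its sites $z\in\Lambda$. Then $\|\Phi_z''\|\le CK\sum_{|x-z|\le1}|\phi_x|^2$.

Since $W$ is even, $\mu$ is centered. By Lemma 5, (1) and Brascamp–Lieb, each coordinate has variance at most $C(d)$ under every linear exponential tilt of $\mu$. So each coordinate is sub-Gaussian with a constant depending only on $d$. This gives (H2).

For the gap, let $f$ be a unit eigenvector of $h_\Lambda$ for its lowest eigenvalue $\lambda_1\le C\ell^{-2}$. Since $W$ is a confining polynomial, $\psi$ is a Schwartz function. The vector $\partial_f\psi$ is orthogonal to $\psi$, and $(H-E_0)\partial_f\psi=-(\partial_fW)\psi$. Integration by parts gives
$$\langle\partial_f\psi,(H-E_0)\partial_f\psi\rangle=\tfrac12\mathbb E\langle f,W''f\rangle\le C\lambda_1,\qquad\|\partial_f\psi\|^2=\tfrac12\mathbb E\langle f,Qf\rangle\ge\tfrac12\sqrt{\lambda_1}.$$
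The first inequality uses $m=g_2=0$ and the moment bound. The gap is therefore at most $C\sqrt{\lambda_1}$. ∎

## 8. Proof of Theorem 3

Take $\lambda=2\sqrt b$ and $\varepsilon=\lambda^{-2}$ in Proposition 6. Now $\Pi$ has nonnegative entries, so (3) gives $Q_{xy}\le0$ for $x\ne y$. The term $n=1$ gives $Q_{xy}\le-1/(2\lambda)$ when $xy$ is an edge. By Lemma 5, $Q\le\lambda I$.

Use the notation of §5. The state $\rho_A$ is a mixture of pure states indexed by $\beta$. Holevo's bound [19] says that a measurement reveals at most $S(A)$ of information about that index. Measuring the position $\alpha$ gives
$$S(A)\ge\mathbb E\,D\big(\mu(\cdot\mid\beta)\,\|\,\mu_A\big),$$
where $D$ is relative entropy.

Write $\mu_A=e^{-U}$ and $\sigma=\nabla U=2\mathbb E[\nabla_\alpha u\mid\alpha]$. Then
$$U''=2\mathbb E[Q_A\mid\alpha]-4\operatorname{Cov}(\nabla_\alpha u\mid\alpha)\le2\lambda I .$$
So $U(\alpha-v)\le U(\alpha)-\langle v,\sigma\rangle+\lambda|v|^2$. Integrating $e^{-U(\alpha-v)}$ gives $\int e^{\langle v,\sigma\rangle}d\mu_A\le e^{\lambda|v|^2}$. The variational formula for relative entropy, optimized over $v$, yields
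$$S(A)\ge\frac1{4\lambda}\sum_{x\in A}\mathbb E\big[\mathbb E[\sigma_x\mid\beta]^2\big].\tag{15}$$

Let $xy$ be an edge with $x\in A$ and $y\in B$. Integration by parts gives $\operatorname{Cov}(2\partial_xu,\phi_y)=0$. By the law of total covariance,
$$\operatorname{Cov}(\sigma_x,\phi_y)=\mathbb E\operatorname{Cov}(-2\partial_xu,\phi_y\mid\alpha).$$
The conditional density of $\beta$ is log-supermodular, so increasing functions of $\beta$ are nonnegatively correlated (the FKG inequality [20]). The function $-2\partial_xu-\phi_y/\lambda$ is increasing in $\beta$. Hence
$$\operatorname{Cov}(\sigma_x,\phi_y)\ge\lambda^{-1}\,\mathbb E\operatorname{Var}(\phi_y\mid\alpha)\ge\frac1{2\lambda^2}.$$
The last step is the Cramér–Rao inequality, with $2Q_{yy}\le2\lambda$.

Also $\operatorname{Var}\phi_y\le\frac12G^\Lambda_{yy}\le C(d)$. By Cauchy–Schwarz, the term of (15) indexed by $x$ is at least $c(d,b)$. Each $x$ lies on $2d$ edges, and the theorem follows. ∎
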